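\documentclass[journal]{IEEEtran}
\usepackage{amsmath,amssymb,cite}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\den}{\mathsf{den}}
\newcommand{\RR}{\mathsf{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\ex}[1]{\left\|#1\right\|_{+}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\title{Syndrome Decoding of Communication Protocols: Randomized Lifting for XOR Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The deterministic communication complexity of a total function $f(x+y)$ over $\F_2^n$ was shown by H.~Hatami, K.~Hosseini and S.~Lovett \emph{(FOCS, 2016)} to be polynomially equivalent to the parity decision tree complexity of $f$. They asked whether the same is true with randomness. For interactive randomized protocols, no polynomial simulation has been known for any fixed number of players. Here the question is answered affirmatively for three or more players: a randomized protocol of cost $c$ for $f(x_1+x_2+x_3)$ yields a randomized parity decision tree of depth $c^{O(1)}$ for $f$, whether $f$ is total or partial.

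For two players, a tree of depth $(c+D)^{O(1)}$ is shown to reproduce the transcript on all but a $2^{-D}$ fraction of the inputs. This answers the question under the uniform distribution, and under every distribution of min-entropy $n-c^{O(1)}$. The worst case for two players remains open.

Both results come from a single decoder, which resembles syndrome decoding of error-correcting index codes. It learns only a coset that contains the input, and it proceeds as if the input were a random member of that coset.

Finally, the decoder is applied to index coding. When the messages are additively shared between two servers, linear codes are shown to be optimal up to a polynomial and a logarithmic factor, even against nonlinear interactive schemes.
\end{abstract}

\section{Introduction}

\subsection{Background}

Several players hold vectors $x_1,\ldots,x_k\in\F_2^n$. They wish to evaluate a function $f$ of the sum $z=x_1+\cdots+x_k$, and to write as few bits as possible on a common blackboard. The function $f(x_1+\cdots+x_k)$ is called an \emph{XOR function}.

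As a small example, suppose that $z$ has weight at most one and that the players want to find it. Each of them announces the syndrome of his own vector with respect to a Hamming code. The announcements add up to the syndrome of $z$, which identifies $z$. This use of linearity goes back to K\"orner and Marton~\cite{KoM}. More generally, the players can evaluate any parity of $z$ with $k$ bits, so they can run any decision tree that queries parities. A \emph{lifting theorem} asserts that they cannot do much better.

For deterministic protocols and total functions, such theorems are known. Montanaro and Osborne~\cite{MO} treated one-way protocols. Yao~\cite{Yao} proved a polynomial equivalence for four interacting players. Hatami, Hosseini and Lovett~\cite{HHL} proved it for two, and posed the randomized case as an open problem. The deterministic two-player statement fails for partial functions~\cite{PS}.

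For randomized protocols of cost $c$, the general bound has been $2^{O(c)}$ queries, obtained by sampling Fourier characters~\cite{Gro,MO}. The closest improvements concern one-way communication. Kannan, Mossel, Sanyal and Yaroslavtsev~\cite{KMSY} treated two players under the uniform distribution, with a loss in the error probability. Hosseini, Lovett and Yaroslavtsev~\cite{HLY} treated worst-case inputs when there are at least $10n$ players. A related result for one-pass streams of polynomial length appears in~\cite{JLY}.

For interactive protocols, consequences of the conjectured lifting theorem have been studied on their own~\cite{CGS,GSTW}, and lifting is known when the messages of a player are restricted in form~\cite{PSh}. The randomized lifting theorem of G\"o\"os, Pitassi and Watson~\cite{GPW} needs a gadget that grows with $n$, and does not apply to XOR.

\subsection{Our contribution}

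Let $\RR_k(f)$ be the bounded-error communication complexity of $f(x_1+\cdots+x_k)$, and let $\RR^{\oplus}(f)$ be the bounded-error parity decision tree complexity of $f$. We prove that for every total or partial $f$ and every $k\ge3$,
\begin{equation}\label{eq:main}
\frac1k\,\RR_k(f)\;\le\;\RR^{\oplus}(f)\;\le\;O\big(\RR_k(f)^{62}\big).
\end{equation}
The bound does not depend on $n$. The tree reproduces the distribution of the whole transcript, so the result covers search and sampling problems too. It also preserves the number of rounds up to a constant factor. We have not tried to reduce the exponent.

For a two-player protocol of cost $c$ and any $D$, we give a tree of depth
\begin{equation}\label{eq:main2}
O\big(c^{41}(c+D)^{21}\big)
\end{equation}
that reproduces the transcript, within any fixed statistical distance, on all but a $2^{-D}$ fraction of the inputs $z$. We do not settle the two-player problem in the worst case. To our knowledge, no polynomial simulation of general interactive randomized protocols was known for any fixed number of players, even under the uniform distribution.

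Our method has a parallel in the work of Dau, Skachek and Chee~\cite{DSC} on error-correcting index codes. There, a linear encoder is judged only by its action on a prescribed set of differences of message vectors. Accordingly, a receiver does not need the true error. It computes a syndrome, and any vector of a suitable affine space around the true error serves equally well. That paper also introduces \emph{static} codes, which are fixed once for a whole family of instances.

Our decoding of a protocol is similar. The decoder keeps a linear code $V$ and knows the syndrome of the input $u$. It draws the next message as if $u$ were a random member of $u+V$. This is accurate if the silent player's set of inputs makes the vectors of a coset interchangeable. The property has to be static: it must hold for whatever the other player says next. We call such a set, together with its code, a \emph{regular pair}. After each message, the speaker's set is cut into regular parts, and the roles are exchanged.

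The difficulty is a threatened circularity. The more parts the speaker uses, the stronger the regularity needed from the silent player, and stronger regularity would seem to need more parts. The main new step (Proposition~\ref{pro:decomp}) is a decomposition in which the number of parts does not depend on the strength of the regularity.

The other tools come from earlier work. Restoring pseudorandomness after each message by a partition is the strategy of~\cite{GPW}. Spread sets and sifting are due to Kelley and Meka~\cite{KM}, and we follow the exposition of Bloom and Sisask~\cite{BS}. They rest on the almost-periodicity method of Croot and Sisask~\cite{CS} and Sanders~\cite{San}. Partitions into spread sets also appear in~\cite{JLLOS}.

Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:model} describes the model and states the simulation theorem. Spread sets are treated in Section~\ref{sec:spread} and regular pairs in Section~\ref{sec:regular}. The decoder is given and analyzed in Section~\ref{sec:decoding}. The bounds (\ref{eq:main}) and (\ref{eq:main2}) are derived in Section~\ref{sec:lifting}. Section~\ref{sec:index} contains an application to index coding, and Section~\ref{sec:concl} lists open questions.

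\section{Preliminaries}\label{sec:prelim}

Throughout, $G$ is a finite vector space over $\F_2$, and $\log$ has base two. All implied constants are absolute. For real functions on $G$, we write $\E f$ for the average of $f$, and
\[
(f*g)(x)=\E_y f(y)g(x+y),\qquad \|f\|_k=(\E|f|^k)^{1/k}.
\]
The \emph{density} of $A\subseteq G$ is $\den(A)=|A|/|G|$. For $A\neq\varnothing$ we put $\vp_A=1_A/\den(A)$.

For a subspace $V\subseteq G$, let $f^V=f*\vp_V$. Thus $f^V(u)$ is the average of $f$ over $u+V$. It depends only on the \emph{syndrome} of $u$, that is, on the values at $u$ of the parity checks that define $V$. We have $(f*g)^V=f^V*g$, and $(f^{V'})^V=f^V$ whenever $V'\subseteq V$. A subset of a coset of $V$ is regarded, after a translation, as a subset of $V$. Convolution inside $V$ is denoted by $*_V$.

The \emph{excess} of a function $h$ is
\[
\ex{h}=\E\max\{h,0\}.
\]
The excess is monotone, subadditive, positively homogeneous and invariant under translations.

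For even $k$, Fourier expansion gives
\[
\|f*g\|_k^k=\sum_{\xi_1+\cdots+\xi_k=0}\ \prod_{j=1}^k\hat f(\xi_j)\hat g(\xi_j).
\]
Hence, by the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:cs}
\|f*g\|_k\le\|f*f\|_k^{1/2}\,\|g*g\|_k^{1/2}.
\end{equation}

The proofs of (\ref{eq:main}) and (\ref{eq:main2}) use one result from the literature without proof.

\begin{theorem}[{\cite[Theorem 3.2]{SS}}]\label{thm:ap}
Let $0<\delta<1$, and let $X,Y,F\subseteq G$ with $\den(X),\den(Y)\ge\alpha>0$. There is a subspace $V$ of codimension
\[
O\big(\delta^{-2}\log^2(2/(\delta\alpha))\log^2(2/\alpha)\big)
\]
such that for all $x\in G$ and $v\in V$,
\[
\big|(\vp_X*\vp_Y*1_F)(x+v)-(\vp_X*\vp_Y*1_F)(x)\big|\le\delta .
\]
\end{theorem}

\section{Protocols and Parity Decision Trees}\label{sec:model}

\subsection{XOR Functions}

In a $k$-player protocol, player $i$ sees his own input $x_i\in G=\F_2^n$, a public random string, and the blackboard. The \emph{cost} is the largest number of bits written. The output is a function of the random string and the transcript. For a possibly partial Boolean function $f$, $\RR_k(f)$ is the least cost of a protocol that outputs $f(x_1+\cdots+x_k)$ with probability at least $2/3$ whenever this value is defined.

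\emph{Random shares} of $z$ are inputs chosen uniformly among those with sum $z$. For a protocol $\Pi$, let $\Pi(z)$ be the joint distribution of the random string and the transcript on random shares of $z$.

A \emph{parity decision tree} queries linear functions of its input adaptively. A randomized tree is a distribution over such trees, and $\RR^\oplus(f)$ is the least depth of one that computes $f$ with error at most $1/3$. A tree has $r$ \emph{rounds} if its queries come in $r$ batches, each chosen before any of its own answers is seen.

\begin{definition}
An \emph{$(R,b)$-protocol} consists of $R$ cycles. In each cycle, players $1$, $2$ and $3$, in this order, write a block of $b$ bits each.
\end{definition}

Any protocol of cost $c\ge1$ for two or three players can be rewritten as a $(c,1)$-protocol. In each cycle the player whose turn it is writes his bit, and the others write zeros.

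\subsection{Protocols with Advice}

Fix deterministic strategies for the first two players, Alice and Bob, in an $(R,b)$-protocol. We regard the third block of each cycle as \emph{advice}, supplied from outside.

Let $\pi$ be a transcript, that is, a string of $3R$ blocks. Let $X_\pi$ be the set of inputs on which Alice, when shown the appropriate prefixes of $\pi$, writes her blocks of $\pi$. Define $Y_\pi$ for Bob in the same way, and put
\[
P_\pi=1_{X_\pi}*1_{Y_\pi}.
\]
If the advice is that of $\pi$, then $P_\pi(u)$ is the probability that Alice and Bob produce $\pi$ on random shares of $u$.

\begin{definition}
A \emph{decoder} is a randomized parity decision tree, with input $u$, that writes the blocks of Alice and Bob in order. It reads each advice block only when the turn of that block comes, and it may stop with failure. We denote by $Q_\pi(u)$ the probability that it completes $\pi$ when it is given the advice of $\pi$.
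\end{definition}

\begin{theorem}[Simulation]\label{thm:sim}
Let $R,b,D\ge1$ be integers and let $0<\eta\le1$. For all strategies of Alice and Bob there is a decoder with $2R$ rounds, and with
\[
O\big(\eta^{-19}R^{40}(D+bR+\log(1/\eta))^{21}\big)
\]
queries in each round, such that
\begin{equation}\label{eq:sim}
\sum_\pi\ex{P_\pi-(1+\eta)Q_\pi}\le2^{-D}.
\end{equation}
The sum extends over all transcripts, with all possible advice.
\end{theorem}

The proof occupies the next three sections. The error in (\ref{eq:sim}) is exponentially small in $D$, while the number of queries is polynomial in $D$.

\section{Spread Sets}\label{sec:spread}

\begin{definition}
A nonempty subset of a coset $W$ is \emph{$(r,\delta)$-spread in $W$} if its density in every coset $W'\subseteq W$ of codimension at most $r$ in $W$ is at most $1+\delta$ times its density in $W$.
\end{definition}

\begin{lemma}\label{lem:peel}
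Let $r,d\ge1$ and $0<\delta\le1$. Every $S\subseteq G$ is a disjoint union of a set of density less than $2^{-d}$ and of sets $S_i$ with the following property. Each $S_i$ is $(r,\delta)$-spread in a coset $W_i$ of codimension at most $rd/\delta$, and has density at least $2^{-d}$ in $W_i$.
\end{lemma}
\begin{IEEEproof}
Suppose that the part $S'$ not yet removed has density at least $2^{-d}$. Start from $W=G$. While $S'\cap W$ is not spread in $W$, replace $W$ by a coset that witnesses this. Each move multiplies the density by more than $1+\delta\ge2^\delta$, so there are at most $d/\delta$ moves. Remove $S'\cap W$ and repeat.
\end{IEEEproof}

The next lemma is a form of the main step of Kelley and Meka~\cite{KM}. A proof is given in the Appendix.

\begin{lemma}\label{lem:sift}
Let $0<\delta\le1/100$ and $d\ge1$, and let $k\ge\delta^{-1}\ln(2/\delta)$ be an integer. There is $r_1=O(\delta^{-2}k^4d^4)$ for which the following holds. If $\sigma\ge2^{-d}$, and $S\subseteq G$ has density at most $\sigma$ in every coset of codimension at most $r_1$, then
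\[
\|1_S*1_S\|_k^{1/2}\le\frac{\sigma}{1-2\delta}.
\]
\end{lemma}

We deduce that convolution with a spread set flattens an arbitrary set from above.

\begin{lemma}\label{lem:smooth}
Let $0<\delta\le1/100$ and $d\ge\log(1/\delta)$. There is $r_2=O(\delta^{-7}d^9)$ for which the following holds. If $C$ is $(r_2,\delta)$-spread in $G$ and $\den(C)\ge2^{-d}$, then every $B\subseteq G$ satisfies
\[
\ex{1_B*\vp_C-(1+9\delta)\den(B)}\le2^{-d}.
\]
\end{lemma}
\begin{IEEEproof}
Let $k$ be the least even integer with $k\ge2d/\delta$. Take $r_1$ from Lemma~\ref{lem:sift}, with $3d$ in place of $d$, and put $r_2=\lceil r_1(1+3d/\delta)\rceil$. Write $\sigma=\den(C)$. Partition $B$ by Lemma~\ref{lem:peel}, with parameters $r_1$, $3d$ and $\delta$, into spread parts $B_i$ and a remainder $B_0$.

Consider a spread part $B_i$. After a translation, it is $(r_1,\delta)$-spread in a subspace $V$, where it has density $\gamma\ge2^{-3d}$. For $a\in G$, let $C_a=(C+a)\cap V$. A coset of codimension at most $r_1$ in $a+V$ has codimension at most $r_2$ in $G$, so $C$ has density at most $(1+\delta)\sigma$ in it. By (\ref{eq:cs}) and Lemma~\ref{lem:sift}, both applied inside $V$,
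\[
\|1_{B_i}*_V1_{C_a}\|_k\le\Big(\frac{1+\delta}{1-2\delta}\Big)^2\gamma\sigma\le(1+7\delta)\gamma\sigma .
\]
For $v\in V$ we have
\[
(\vp_{B_i}*\vp_C)(a+v)=(\gamma\sigma)^{-1}(1_{B_i}*_V1_{C_a})(v).
\]
Averaging $k$th powers over $a$ gives $\|\vp_{B_i}*\vp_C\|_k\le1+7\delta$.

The remainder satisfies $1_{B_0}*\vp_C\le\den(B_0)/\sigma\le2^{-2d}$ everywhere. By the triangle inequality, $h=1_B*\vp_C$ has
\[
\|h\|_k\le M:=(1+7\delta)\den(B)+2^{-2d}.
\]
By Markov's inequality, $h$ exceeds $(1+\delta)M$ on a set of density at most $(1+\delta)^{-k}\le2^{-2d}$. Since $0\le h\le1$ and $(1+\delta)M\le(1+9\delta)\den(B)+2\cdot2^{-2d}$, the excess in question is at most $3\cdot2^{-2d}\le2^{-d}$.
\end{IEEEproof}

\section{Regular Pairs}\label{sec:regular}

In this section we fix $0<\eps\le1$ and integers $p\ge K\ge\log(100/\eps)$.

\subsection{The Static Property}

\begin{definition}\label{def:regular}
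Let $B\subseteq G$ be nonempty and let $V$ be a subspace. The pair $(B,V)$ is \emph{regular} if
\[
\ex{1_B*\mu-(1+\eps)1_B^V}\le2^{-K}\den(B)
\]
for every function $\mu$ with $\E\mu=1$ and $0\le\mu\le2^p\vp_V$.
\end{definition}

In words, adding a random vector from any dense part of the code $V$ has nearly the same effect on $B$ as adding a random codeword. The parameter $p$ measures the strength of this requirement.

\begin{example}
If $B$ is a union of cosets of $V$, then $1_B*\mu=1_B=1_B^V$, so $(B,V)$ is regular. Now let $B$ be a hyperplane, $V=G$ and $\eps\le1/2$. The choice $\mu=\vp_B$ gives an excess of $(1-\eps)/4$, so the pair is not regular. Adding the parity check that defines $B$ makes it regular.
\end{example}

The next lemma shows that one code $V$ serves for a whole family of functions $g$.

\begin{lemma}\label{lem:static}
Let $(B,V)$ be regular. Let $g:G\to[0,1]$ vanish outside a union $S$ of cosets of $V$. Then
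\begin{multline*}
\ex{1_B*g-(1+\eps)(1_B*g)^V}\\
\le\big(2^{-K}\,\E g+2^{-p}\den(S)\big)\den(B).
\end{multline*}
\end{lemma}
\begin{IEEEproof}
Write $g=\sum_W g_W$, where $W$ runs over the cosets of $V$ in $S$ and $g_W=g1_W$. By subadditivity we may bound each term separately.

If $\E g_W\ge2^{-p}\den(W)$, then $g_W/\E g_W$ is a translate of a function $\mu$ allowed in Definition~\ref{def:regular}. Since $(1_B*\mu)^V=1_B^V$, the term contributes at most $2^{-K}\E g_W\den(B)$. Otherwise it contributes at most $\E(1_B*g_W)\le2^{-p}\den(W)\den(B)$.
\end{IEEEproof}

\subsection{Decomposition into Regular Pairs}

If a pair is not regular, then a smaller code increases the density of the set within cosets. It is essential that the fraction of the set on which this happens does not depend on $p$.

\begin{lemma}\label{lem:increment}
There is $r_3=O(\eps^{-8}p^{10})$ for which the following holds. Suppose that $B\neq\varnothing$, that $|B+V|\le2^K|B|$, and that $(B,V)$ is not regular. Then there is a subspace $V'\subseteq V$, of codimension at most $r_3$ in $V$, such that the set
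\[
B'=\big\{y\in B\;:\;1_B^{V'}(y)\ge(1+\eps/2)\,1_B^V(y)\big\}
\]
has $|B'|\ge2^{-K-3}|B|$.
\end{lemma}
\begin{IEEEproof}
Write $\beta=\den(B)$. For $\mu\ge0$ with $\E\mu=1$, let
\[
\Phi(\mu)=\ex{1_B*\mu-(1+\eps)1_B^V}.
\]
Then $\Phi$ is convex, $\Phi\le\beta$, and $\Phi(\mu)$ does not change when $\mu$ is translated by a vector of $V$. The functions allowed in Definition~\ref{def:regular} form a polytope. Its vertices are the functions $\vp_C$ with $C\subseteq V$ and $|C|=\max\{1,2^{-p}|V|\}$. Hence $\Phi(\vp_C)>2^{-K}\beta$ for one such $C$.

Put $\delta=\eps/100$ and $d=p+2K+2$, and take $r_2$ from Lemma~\ref{lem:smooth}. Partition $C$ inside $V$ by Lemma~\ref{lem:peel}, with parameters $r_2$, $d$ and $\delta$. The remainder is less than a $2^{p-d}\le2^{-K-1}$ fraction of $C$. By convexity, some spread part $C'$ has
\begin{equation}\label{eq:inc1}
\Phi(\vp_{C'})>2^{-K-1}\beta .
\end{equation}
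After a translation, $C'$ is $(r_2,\delta)$-spread in a subspace $V'\subseteq V$, where it has density at least $2^{-d}$. The codimension of $V'$ in $V$ is at most $r_2d/\delta=O(\eps^{-8}p^{10})$.

Apply Lemma~\ref{lem:smooth} inside each coset of $V'$ that meets $B$. On the other cosets, both $1_B*\vp_{C'}$ and $1_B^{V'}$ vanish. Since $B+V'\subseteq B+V$, we obtain
\begin{equation}\label{eq:inc2}
\ex{1_B*\vp_{C'}-(1+9\delta)1_B^{V'}}\le2^{K-d}\beta\le2^{-K-2}\beta .
\end{equation}
By (\ref{eq:inc1}), (\ref{eq:inc2}) and subadditivity, the function
\[
h=(1+9\delta)1_B^{V'}-(1+\eps)1_B^V
\]
has $\ex{h}>2^{-K-2}\beta$.

Let $X$ be the set on which $1_B^{V'}\ge(1+\eps/2)1_B^V$. It is a union of cosets of $V'$, and $B'=B\cap X$. Since $(1+9\delta)(1+\eps/2)\le1+\eps$, we have $h\le0$ outside $X$. On $X$ we have $h\le2\cdot1_B^{V'}$. Therefore $\ex{h}\le2\den(B')$, which gives the claim.
\end{IEEEproof}

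\begin{definition}
A pair $(B,V)$ is \emph{$\tau$-thick} if $B$ has density at least $\tau$ in every coset of $V$ that it meets. In this case $|B+V|\le|B|/\tau$.
\end{definition}

Put
\begin{equation}\label{eq:TL}
T=\lceil2K/\eps\rceil,\qquad L=(K+3)T+K .
\end{equation}
Neither number depends on $p$.

\begin{proposition}\label{pro:decomp}
Let $A\subseteq G$, let $V$ be a subspace, and let $2^{-K}\le\tau\le1$. There are at most $2^L$ disjoint sets $A_i\subseteq A$, and subspaces $V_i\subseteq V$, such that
\begin{enumerate}
\item every pair $(A_i,V_i)$ is regular and $\tau$-thick;
\item every $V_i$ has codimension at most $Tr_3$ in $V$;
\item at most $2\tau|A+V|$ points of $A$ lie outside $\bigcup_iA_i$.
\end{enumerate}
\end{proposition}
\begin{IEEEproof}
We first extract one regular pair from a $\tau$-thick pair $(B,V)$ with $B\ne\varnothing$. If $(B,V)$ is not regular, Lemma~\ref{lem:increment} applies and gives $(B',V')$. The set $B'$ contains all of $B\cap(y+V')$ whenever it contains $y$. Hence $(B',V')$ is $(1+\eps/2)\tau$-thick, and we can repeat the step.

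Thickness is at most one, and $1+\eps/2\ge2^{\eps/2}$, so there are at most $T$ steps. We end with a regular $\tau$-thick pair $(B^*,V^*)$. Here $B^*\subseteq B$ has at least $2^{-(K+3)T}|B|$ points, and $V^*$ has codimension at most $Tr_3$ in $V$.

Now let $A'$ be the part of $A$ not yet removed. Let $B$ consist of the points of $A'$ in those cosets of $V$ in which $A'$ has density at least $\tau$. Then $|A'\setminus B|\le\tau|A+V|$. If $|B|\le\tau|A+V|$, we stop, and 3) holds. Otherwise we extract a pair from $(B,V)$, remove its set, and repeat. Every removed set has at least
\[
2^{-(K+3)T}\tau|A+V|\ge2^{-L}|A|
\]
points, so at most $2^L$ sets are removed.
\end{IEEEproof}

\section{Syndrome Decoding}\label{sec:decoding}

We now prove Theorem~\ref{thm:sim}. The parameters are chosen in the following order:
\begin{gather*}
\eps=\frac{\eta}{6R},\qquad
t=D+bR+b+4+\Big\lceil\log\frac{600R}{\eta}\Big\rceil,\\
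K=2Rt,\qquad p=b+L+2K,
\end{gather*}
where $L$ is given by (\ref{eq:TL}). The choice of $p$ is legitimate because $L$ does not depend on it. We have $p\ge K\ge\log(100/\eps)$, as Section~\ref{sec:regular} requires.

\subsection{The States and the Decoder}

A \emph{state} of level $j\in\{0,\ldots,2R\}$ consists of sets $A,B\subseteq G$, a subspace $V$, and a transcript prefix. The prefix contains $j$ blocks of Alice and Bob, and the advice that precedes the next such block. Every state will have three properties.
\begin{enumerate}
\item[(S1)] All inputs in $A\times B$ are consistent with the prefix.
\item[(S2)] $|A+V|\le2^{tj}|A|$ and $|B+V|\le2^{tj}|B|$.
\item[(S3)] The pair $(B,V)$ is regular if $j$ is even, and the pair $(A,V)$ is regular if $j$ is odd.
\end{enumerate}
The initial state has $A=B=V=G$ and the empty prefix.

We describe the children of a state $s$ of even level $j<2R$, at which Alice speaks. At odd levels the two players exchange roles, and the next advice block is appended to the prefix after Bob's block.

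Split $A$ into at most $2^b$ classes according to Alice's next block. Apply Proposition~\ref{pro:decomp} to each class, with $\tau=2^{-t(j+1)}\ge2^{-K}$, making all choices by a fixed rule. This gives at most $2^{b+L}$ pairs $(A_i,V_i)$ in total. The $i$th child consists of $A_i$, $B$, $V_i$, and the prefix extended by the block that Alice writes on $A_i$.

The children satisfy (S1) and (S3) by construction. They satisfy (S2) because $(A_i,V_i)$ is $\tau$-thick and $B+V_i\subseteq B+V$. By (S2) for $s$,
\begin{equation}\label{eq:left}
\Big|A\setminus\bigcup_iA_i\Big|\le2^{b+1}\tau|A+V|\le2^{b+1-t}|A|.
\end{equation}
The states do not depend on the input $u$. Define
\[
w_s=(1_A*1_B)^V,\qquad q_i=(1_{A_i}*1_B)^V .
\]
Then $\sum_iq_i\le w_s$, and these functions depend only on the syndrome with respect to $V$. We read $q_i/w_s$ as zero where $w_s=0$. Elsewhere, $q_i(u)/w_s(u)$ is the probability that $x\in A_i$ when $(x,y)$ is uniform among the pairs of $A\times B$ with $x+y\in u+V$.

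\begin{figure}[htb]
\hrule\vspace{1.5ex}
\begin{itemize}
\item \emph{Input:} parity queries to $u$, and the advice. Begin in the initial state, and repeat Steps 1--3 a total of $2R$ times.
\item \emph{Step 1:} In state $s$, use the known syndrome of $u$ to choose child $i$ with probability $q_i(u)/w_s(u)$. Fail with the remaining probability.
\item \emph{Step 2:} Write the block of that child. If it is Bob's block, read the next advice block. Move to the child.
\item \emph{Step 3:} Query, in one batch, the parity checks that define $V_i$ inside $V$.
\item \emph{Output:} the transcript.
\end{itemize}
\vspace{1.5ex}\hrule
\caption{Syndrome decoding of a protocol.}\label{fig:dec}
\end{figure}

The decoder is shown in Figure~\ref{fig:dec}. It has $2R$ rounds. Since $p=O(K^2/\eps)$, the number of queries in a round is at most
\[
Tr_3=O(K^{21}\eps^{-19})=O(\eta^{-19}R^{40}t^{21}).
\]
As $t=O(D+bR+\log(1/\eta))$, this is the bound stated in Theorem~\ref{thm:sim}.

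\subsection{Analysis of the Error}

Fix the advice sequence. The rectangles $A\times B$ of the states of any one level are then disjoint, so
\begin{equation}\label{eq:disjoint}
\sum_{s\text{ of level }j}\den(A)\den(B)\le1 .
\end{equation}
Let $Q_s(u)$ be the probability that the decoder reaches $s$, and put
\[
\Delta_j=\sum_{s\text{ of level }j}\ex{w_s-(1+\eps)^jQ_s}.
\]

\begin{lemma}\label{lem:rec}
We have $\Delta_0=0$, and $\Delta_{j+1}\le(1+\eps)\Delta_j+2^{1-K}$ for $0\le j<2R$.
\end{lemma}
\begin{IEEEproof}
At the initial state, $w_s=Q_s=1$. Let $s$ have level $j$, and suppose by symmetry that Alice speaks. Write $w_i$ and $Q_i$ for the functions that belong to the $i$th child.

The function $g_i=1_{A_i}^{V_i}$ takes values in $[0,1]$, vanishes outside $A+V$, and has mean $\den(A_i)$. Moreover, $w_i=1_B*g_i$, and $q_i=(1_B*g_i)^V$ because $V_i\subseteq V$. The pair $(B,V)$ is regular by (S3). We apply Lemma~\ref{lem:static} to each of the at most $2^{b+L}$ children. Using $\den(A+V)\le2^K\den(A)$ from (S2), we get
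\begin{align}
\sum_i&\ex{w_i-(1+\eps)q_i}\notag\\
&\le\big(2^{-K}+2^{b+L+K-p}\big)\den(A)\den(B)\notag\\
&=2^{1-K}\den(A)\den(B).\label{eq:step}
\end{align}

By Step 1 of the decoder, $Q_i=Q_s\,q_i/w_s$. Therefore, at every point,
\begin{multline*}
w_i-(1+\eps)^{j+1}Q_i=\big[w_i-(1+\eps)q_i\big]\\
+(1+\eps)\frac{q_i}{w_s}\big[w_s-(1+\eps)^jQ_s\big].
\end{multline*}
This also holds where $w_s=0$, since $q_i=0$ there. Take positive parts, sum over $i$, and use $\sum_iq_i/w_s\le1$. Then average over $u$ and sum over $s$. The claim follows from (\ref{eq:step}) and (\ref{eq:disjoint}).
\end{IEEEproof}

\begin{IEEEproof}[Proof of Theorem~\ref{thm:sim}]
By the choice of $\eps$,
\[
(1+\eps)^{2R+1}\le e^{\eta/2}\le1+\eta\le2 .
\]
Lemma~\ref{lem:rec} thus gives $(1+\eps)\Delta_{2R}\le8R\,2^{-K}$.

At a state $s$ of the last level, $(B,V)$ is regular. Lemma~\ref{lem:static}, with $g=1_A$ and $S=A+V$, gives
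\[
\ex{1_A*1_B-(1+\eps)w_s}\le2^{1-K}\den(A)\den(B).
\]
Combining these two bounds with (\ref{eq:disjoint}), we obtain
\begin{equation}\label{eq:last}
\sum_{s\text{ of level }2R}\ex{1_A*1_B-(1+\eta)Q_s}\le10R\,2^{-K}.
\end{equation}

For the fixed advice, the rectangles $X_\pi\times Y_\pi$ partition $G\times G$. By (S1), each final state lies inside the rectangle of its transcript. By (\ref{eq:left}) and (\ref{eq:disjoint}), the final states cover all of $G\times G$ except for a fraction of at most $2R\cdot2^{b+1-t}$.

Hence $P_\pi$ is the sum of $1_A*1_B$ over the final states with transcript $\pi$, plus a nonnegative function. The means of these nonnegative functions add up to at most $R\,2^{b+2-t}$. Also, $Q_\pi$ is the sum of $Q_s$ over the same states. By (\ref{eq:last}), the transcripts with the fixed advice contribute at most
\[
10R\,2^{-K}+R\,2^{b+2-t}\le R\,2^{b+4-t}\le2^{-D-bR}
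\]
to the sum in (\ref{eq:sim}). There are $2^{bR}$ advice sequences, so (\ref{eq:sim}) follows.
\end{IEEEproof}

\section{The Lifting Theorems}\label{sec:lifting}

For a decoder as in Theorem~\ref{thm:sim}, put
\[
e(u)=\sum_\pi\max\{P_\pi(u)-(1+\eta)Q_\pi(u),\,0\},
\]
so that $\E e\le2^{-D}$. Suppose that a deterministic rule chooses each advice block from the preceding blocks. Call $\pi$ \emph{admissible} if its advice obeys this rule. Under the rule, Alice and Bob produce an admissible $\pi$ with probability $P_\pi(u)$. The decoder produces it with probability $Q_\pi(u)$, because it reads no advice ahead of time. Neither produces any other transcript.

For every set $\mathcal S$ of admissible transcripts,
\[
\sum_{\pi\in\mathcal S}P_\pi(u)\le\sum_{\pi\in\mathcal S}Q_\pi(u)+\eta+e(u).
\]
So, for every rule, the statistical distance between the true and the simulated transcript is at most
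\begin{equation}\label{eq:tv}
\eta+e(u).
\end{equation}

\subsection{Three or More Players}

\begin{theorem}\label{thm:three}
Let $\Pi$ be a public-coin three-player $(R,b)$-protocol, and let $0<\eta\le1$. There is a randomized parity decision tree with $2R$ rounds, and with
\[
O\big(\eta^{-19}R^{40}(bR+\log(1/\eta))^{21}\big)
\]
queries in each round, whose output on \emph{every} input $z$ is within statistical distance $2\eta$ of $\Pi(z)$.
\end{theorem}
\begin{IEEEproof}
The tree draws the public random string, which fixes the strategies. It then draws $x_3\in G$ uniformly and runs the decoder of Theorem~\ref{thm:sim}, with $D=\lceil\log(2/\eta)\rceil$, on $u=z+x_3$. A parity of $u$ costs one query to $z$. The advice consists of the blocks of the third player, which the tree computes from $x_3$.

Given $x_3$, the other two random shares of $z$ are random shares of $u$. By (\ref{eq:tv}), the distance given $x_3$ is at most $\eta+e(z+x_3)$. The decoder does not depend on $x_3$, and $z+x_3$ is uniform for every $z$. Averaging over $x_3$ bounds the distance by $\eta+2^{-D}\le2\eta$.
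\end{IEEEproof}

\begin{corollary}[Randomized lifting]
Every total or partial Boolean function $f$ on $\F_2^n$ satisfies (\ref{eq:main}) for all $k\ge3$.
\end{corollary}
\begin{IEEEproof}
The players can answer a parity query with $k$ bits, which gives the first inequality.

For the second, take a $k$-player protocol of cost $c\ge1$; the case $c=0$ is trivial. Let the third player also act for players $4,\ldots,k$, whose inputs are set to zero. Rewrite the result as a $(c,1)$-protocol and apply Theorem~\ref{thm:three} with $\eta=1/24$. We get a tree of depth $O(c^{62})$ with error at most $5/12$. A constant number of repetitions reduces the error to $1/3$.
\end{IEEEproof}

\begin{remark}
Consider an $R$-pass streaming algorithm with $b$ bits of memory that computes $f$ on streams of at most $3n$ coordinate flips. Three players can run it by posting its memory, so it gives an $(R,b)$-protocol. By Theorem~\ref{thm:three}, $f$ has an adaptive linear sketch with $2R$ rounds and $(Rb)^{O(1)}$ parities.
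\end{remark}

\subsection{Two Players}

\begin{theorem}\label{thm:two}
Let $\Pi$ be a public-coin two-player protocol of cost $c\ge1$. Let $D\ge0$ be an integer and let $0<\eta\le1$. There is a randomized parity decision tree of depth
\[
O\big(\eta^{-19}c^{41}(c+D+\log(1/\eta))^{21}\big)
\]
whose output on $z$ is at statistical distance $\rho(z)$ from $\Pi(z)$, where
\begin{enumerate}
\item $\rho(z)\le2\eta$ for all but a $2^{-D}$ fraction of the inputs $z$;
\item the mean of $\rho$ is at most $2\eta$ under every distribution on $\F_2^n$ of min-entropy at least $n-D$.
\end{enumerate}
\end{theorem}
\begin{IEEEproof}
Rewrite $\Pi$ as a $(c,1)$-protocol in which all advice is zero. The tree draws the public random string and runs the decoder on $z$, with $D+\lceil\log(2/\eta)\rceil$ in place of $D$. Let $\bar e$ be the average of $e$ over the random string. Then $\E\bar e\le\eta2^{-D}$, and $\rho\le\eta+\bar e$ by (\ref{eq:tv}).

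Part 1) follows from Markov's inequality. Part 2) holds because the distribution is at most $2^D$ times the uniform one at every point.
\end{IEEEproof}

In particular, let $z$ have min-entropy at least $n-D$, and suppose that $c$ bits suffice to compute $f(z)$ from two random shares with error $\theta$. By fixing the randomness of the tree, we obtain a deterministic parity decision tree of depth $((c+D)/\eta)^{O(1)}$ with error at most $\theta+2\eta$.

\begin{remark}\label{rem:exc}
Our method needs the average over $u$. If $B$ is a typical random set of density $1/2$, then $1_B*1_B$ is close to $1/4$ at all nonzero points, and close to $1/2$ at zero. Averaging over a code of small redundancy erases this exceptional value. A third share makes $u$ uniform, and for this reason Theorem~\ref{thm:three} has no exceptional inputs.
\end{remark}

\section{Application: Index Coding with Two Servers}\label{sec:index}

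An index coding instance $\HH$ has a message vector $z\in\F_2^n$ and $m$ receivers. Receiver $i$ knows the coordinates of $z$ in a set $\mathcal X_i$, and wants the coordinate $j(i)\notin\mathcal X_i$. Following~\cite{DSC}, define
\[
\I(\HH)=\{v\;:\;v_{\mathcal X_i}=0\text{ and }v_{j(i)}=1\text{ for some }i\}.
\]
It is proved in~\cite[Sec.~III]{DSC} that a linear encoder $z\mapsto zM$ serves all receivers in the presence of $\delta$ errors if and only if $vM$ has weight at least $2\delta+1$ for every $v\in\I(\HH)$. For $\delta=0$, the least length of such an encoder is the min-rank $\kappa_2(\HH)$.

With a single server, nonlinear codes can be far shorter. For every $\gamma>0$ and all large $n$, Lubetzky and Stav~\cite{LS} give instances with $m=n$ and $\kappa_2(\HH)\ge n^{1-\gamma}$ that have nonlinear codes of length at most $n^\gamma$. We show that a gap of this size cannot survive when the messages are shared.

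\begin{definition}
In a \emph{two-server scheme}, the servers hold random shares of a uniform $z$ and run a public-coin protocol. Each receiver sees the random string, the transcript and its own side information. It must output the bit it wants with probability at least $2/3$.
\end{definition}

A linear encoder $M$ of length $N$ gives a two-server scheme of cost $2N$, in which each server broadcasts the encoding of its share.

\begin{theorem}
If $\HH$ has a two-server scheme of cost $c\ge1$, then
\[
\kappa_2(\HH)=O\big(c^{62}\log(2m)\big).
\]
Moreover, for every $\delta\ge0$, $\HH$ has a linear $\delta$-error-correcting index code of length $O(c^{62}\log(2m)+\delta)$.
\end{theorem}
\begin{IEEEproof}
Apply Theorem~\ref{thm:two} with $D=0$ and $\eta=1/30$. We obtain a randomized tree of depth $q=O(c^{62})$. Given its output in place of the real broadcast, each receiver succeeds with probability at least $3/5$.

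Condition on the randomness of the tree and on the leaf reached. Then $z$ is uniform on a coset of a subspace $V$ of codimension at most $q$. Call $V$ \emph{good for $i$} if it contains no $v$ with $v_{\mathcal X_i}=0$ and $v_{j(i)}=1$. If such a $v$ exists, then adding it to $z$ preserves the view of receiver $i$ and flips the wanted bit. The receiver then succeeds with probability exactly $1/2$. Therefore $V$ is good for $i$ with probability at least $1/5$.

Take $\lceil5\ln(2m)\rceil$ independent copies of $V$. With probability at least $1/2$, every receiver has a good copy, and then the intersection of the copies is disjoint from $\I(\HH)$. Choose $M$ whose left kernel is this intersection. It needs at most $q\lceil5\ln(2m)\rceil$ columns, and it satisfies the criterion of~\cite{DSC} with $\delta=0$.

For general $\delta$, follow $M$ by a binary linear code of minimum distance $2\delta+1$, as in the $\kappa$-bound of~\cite[Sec.~IV]{DSC}. By the Gilbert--Varshamov bound, such a code of dimension $N$ exists with length $O(N+\delta)$.
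\end{IEEEproof}

\section{Conclusions}\label{sec:concl}

We have shown that randomized protocols for XOR functions with three or more players are polynomially equivalent to randomized parity decision trees. For two players, the same simulation works outside an exponentially small set of inputs. In both cases the transcript is produced from syndromes alone.

The worst case for two players is the main remaining question. By Theorem~\ref{thm:two}, the hard distributions of a counterexample must have an entropy deficiency that is superpolynomial in the communication. Remark~\ref{rem:exc} suggests that a proof would need to do more than replace the input by a random member of its coset.

The exponent in (\ref{eq:main}) is presumably far from optimal. It would also be interesting to obtain similar theorems over the integers, and for quantum protocols.

\appendix[Proof of Lemma~\ref{lem:sift}]

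Let $h=1_S*1_S$ and $\lambda=\|h\|_k^{1/2}$. Suppose that $\lambda>\sigma/(1-2\delta)$, so that in particular $\lambda\ge2^{-d}$. Put
\[
F=\{u\;:\;h(u)<(1-\delta)\lambda^2\}.
\]
Choose $s_1,\ldots,s_k\in G$ independently and uniformly, and let $X=\bigcap_{j}(S+s_j)$. For all $x,y\in G$, the probability that both lie in $X$ is $h(x+y)^k$. Hence the expectation of $\den(X)^2$ is $\lambda^{2k}$. The expectation of $(1_X*1_X*1_F)(0)$ is
\[
\E(h^k1_F)\le(1-\delta)^k\lambda^{2k}\le\frac\delta2\,\lambda^{2k}.
\]
Consequently, some choice of $X$ satisfies
\[
\den(X)^2-\delta^{-1}(1_X*1_X*1_F)(0)\ge\frac12\lambda^{2k}.
\]
For this set, $\den(X)\ge2^{-dk-1}$ and $(\vp_X*\vp_X*1_F)(0)\le\delta$.

Theorem~\ref{thm:ap} gives a subspace $V$ on which $\vp_X*\vp_X*1_F\le2\delta$. Its codimension is at most some $r_1=O(\delta^{-2}k^4d^4)$ that depends only on $\delta$, $k$ and $d$. Averaging over $V$ gives $(\vp_X*\vp_X*1_F^V)(0)\le2\delta$. The left side is a weighted average of values of $1_F^V$, so $1_F^V(u)\le2\delta$ for some $u$. By the definition of $F$,
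\[
h^V(u)\ge(1-2\delta)(1-\delta)\lambda^2\ge(1-2\delta)^2\lambda^2>\sigma^2 .
\]
On the other hand, $h^V=1_S^V*1_S^V$, and $1_S^V\le\sigma$ everywhere by hypothesis. Thus $h^V(u)\le\sigma^2$, a contradiction. \hfill$\blacksquare$

\end{document}
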